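\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\opt}{\operatorname{OPT}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\mc}{\texttt{Max Coverage}}
\newcommand{\uc}{\texttt{Max Unique Coverage}}

\title{Sublinear-Space Streaming Is Local:\\ Set Systems of Bounded Cardinality and Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine what can be estimated in sublinear space about a stream of subsets of $[n]$, when sets have size at most $d$ and elements lie in at most $r$ sets. Here $d$ and $r$ are constants, and bounded-degree graphs are the case $d=2$. We prove:
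\begin{itemize}
\item Any two instances with close constant-radius neighborhood statistics become indistinguishable, after a small perturbation, to algorithms with $O(1)$ passes and $n^{1-\epsilon}$ space.
\item Consequently, for \emph{every} isomorphism-invariant Lipschitz parameter, four models achieve the same optimal error: $O(1)$ queries; $O(1)$ passes and $O(\log n)$ space; one pass and $n^{1-\Omega(1)}$ space; and $O(1)$ passes and $n^{1-\Omega(1)}$ space.
\item For estimating a linear-size optimum of \mc, the threshold is the ratio $1-(1-1/r)^r$. Logarithmic space approaches it, while for large $d$ improving on it takes $\Omega(n)$ space in any constant number of passes.
\end{itemize}
The proof writes the acceptance probability of an algorithm as a linear functional of the subgraph generating polynomial of the input, and compares two inputs by a cluster expansion.
\end{abstract}

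\section{Introduction}

\paragraph{Problem Description.}
A \emph{$(d,r)$-instance} is a collection of distinct nonempty subsets of $[n]$ in which every set has at most $d$ elements and every element lies in at most $r$ sets. The sets arrive in an adversarial order. Throughout, $d$ and $r$ are constants.

McGregor, Tench and Vu~\cite{MTV} showed that bounding $d$ or $r$ makes coverage problems tractable in a stream. Given a budget $k$, \mc{} asks for at most $k$ sets with the largest union. \uc{} asks for at most $k$ sets that maximize the number of elements lying in exactly one of them. Their algorithms use space polynomial in $k$, which is sublinear only when $k$ is small. When $k=\Theta(n)$, even a solution does not fit in sublinear space, and one asks for its value, as is usual for cuts and matchings. This raises a general question:
\begin{quote}
\emph{Which quantities can be estimated in sublinear space, and how accurately?}
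\end{quote}

Let $\dist(G,H)$ be the least number of set insertions and deletions that turn $G$ into an isomorphic copy of $H$. A \emph{parameter} is a function $P$ such that, for some constant $L$,
\[
|P(G)-P(H)|\le L\cdot\dist(G,H)
\]
for all instances on the same universe. Examples are both coverage optima, maximum cut, minimum bisection, the independence and domination numbers, and the distance to any isomorphism-closed property. We answer the question for all parameters.

\paragraph{Relationship to Local Algorithms.}
Two elements are adjacent if some set contains both, and this defines distances between elements. The \emph{$R$-ball} of an element $v$ is rooted at $v$ and consists of the sets containing an element at distance less than $R$ from $v$. Let $\nu_R(G)$ be the distribution of the isomorphism class of the $R$-ball of a uniformly random element.

In the bounded-degree query model~\cite{GR}, a query $(v,i)$ returns the $i$th set containing $v$. Constantly many queries suffice to estimate $\nu_R$. Local algorithms of this kind are a standard source of streaming algorithms, both in random order~\cite{MMPS,PS} and in adversarial order~\cite{HP,SSSV}. A streaming algorithm, however, reads the whole input, may keep $n^{0.99}$ bits, and may compute arbitrary hashes and sketches. We show that none of this helps.

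\subsection{Our Results}

\paragraph{(A) Locality.}
Our main result says that a streaming algorithm learns nothing robust beyond $\nu_R$.

\begin{theorem}\label{thm:main}
For all $d,r,p\ge1$ and $\epsilon,\delta\in(0,1/2)$ there are $R$ and $\beta>0$ such that the following holds for all large $n$. Let $G,H$ be $(d,r)$-instances on $[n]$ with $\|\nu_R(G)-\nu_R(H)\|_1\le\beta$. Then there are random streams $\tilde G,\tilde H$ such that:
\begin{enumerate}
\item both are always $(d,r)$-instances on $[n]$;
\item each of $\dist(\tilde G,G)\le\delta n$ and $\dist(\tilde H,H)\le\delta n$ holds with probability at least $1-\delta$;
\item every $p$-pass algorithm with $n^{1-\epsilon}$ bits of memory accepts $\tilde G$ and $\tilde H$ with probabilities that differ by at most $1/n$.
\end{enumerate}
\end{theorem}

The instances are arbitrary. They may be connected, expanding, or full of short cycles. Some perturbation is necessary, since an algorithm can count the sets exactly.

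\paragraph{(B) Equivalence of Models.}
The \emph{optimal error} of $P$ in a model is the infimum of those $\alpha$ for which some algorithm returns $P(G)\pm\alpha n$ with probability at least $2/3$, for all large $n$. The constants in the resource bounds may depend on $\alpha$. Define
\[
\alpha^*(P)=\inf_{R,\,\beta>0}\ \limsup_{n\to\infty}\ \max\Big\{\frac{|P(G)-P(H)|}{2n}:\ \|\nu_R(G)-\nu_R(H)\|_1\le\beta\Big\},
\]
where $G,H$ range over the $(d,r)$-instances on $[n]$.

\begin{theorem}\label{thm:equiv}
For every parameter $P$, the optimal error equals $\alpha^*(P)$ in each of these models:
\textup{(i)} $O(1)$ queries;
\textup{(ii)} $O(1)$ passes and $O(\log n)$ bits;
\textup{(iii)} one pass and $n^{1-\Omega(1)}$ bits;
\textup{(iv)} $O(1)$ passes and $n^{1-\Omega(1)}$ bits.
\end{theorem}

Thus every super-constant query lower bound for estimating a parameter is also an $n^{1-o(1)}$ space lower bound for any constant number of passes and any strictly smaller error.

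\paragraph{(C) Coverage.}
For specific problems the method can give linear lower bounds. Let $\rho_r=1-(1-1/r)^r$.

\begin{theorem}\label{thm:cov}
Fix $r\ge2$ and $\zeta>0$.
\begin{enumerate}
\item For every $d$ and in each of the four models, an algorithm returns with probability at least $2/3$ a value $v$ with $\rho_rv-\zeta n\le\opt\le v+\zeta n$, where $\opt$ is the optimum of \mc.
\item There is a $d$ such that, for every constant $p$ and some $k=\Theta(n)$, a $p$-pass algorithm needs $\Omega(n)$ bits to estimate \mc{} within a factor $1/\rho_r-\zeta$. The same holds for \uc{} and the factor $(1-1/r)^{1-r}-\zeta$.
\end{enumerate}
\end{theorem}

\subsection{Technical Summary and Comparisons}

\paragraph{Technical Summary.}
We split the sets among constantly many players, name the elements at random, and replace a small fraction of the sets by noise. The acceptance probability is then $\cL(Z_G)$. Here $Z_G$ is the formal sum of the isomorphism classes of all subcollections of $G$, and $\cL$ is a linear functional that depends only on the protocol. With disjoint union as the product, we can write $Z_H=Z_GW$. The proof has three steps.
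\begin{itemize}
\item The series $\log Z_G$ is linear in the counts of connected subcollections. If the small counts of $G$ and $H$ agree, then $W$ is close to $1$ in a norm that gives geometrically small weight to large subcollections.
\item For a collection $F$ that is not too large, $\cL(Z_G\cdot[F])$ is geometrically small in $|F|$. We prove this by induction over the messages. This is where the number of passes enters.
\item The remaining, very large terms of $W$ are removed by analytic continuation in the noise rate.
\end{itemize}

\paragraph{Comparison to Related Work.}
Earlier lower bounds in this regime treat one problem or one family at a time. They include cycle counting and its consequences~\cite{VY,AKSY,AN} and maximum cut~\cite{KKS,KK}. The closest work is that of Fei, Minzer and Wang~\cite{FMW1,FMW2}; see also~\cite{STV}. They show that the multi-pass threshold of a constraint satisfaction problem is given by the basic linear program, which also gives Yoshida's constant-query threshold~\cite{Yos}. For that family their bounds are quantitatively stronger than ours and allow more passes. Theorem~\ref{thm:equiv} shows that this agreement between streaming and querying holds for every parameter. We know of no earlier general converse to the simulations of local algorithms cited above.

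Kapralov et al.~\cite{KMNT} used locally identical graphs to bound the number of random edge samples needed for matching size. Theorem~\ref{thm:main} allows such pairs to be used against unrestricted streaming algorithms. For coverage, the known bounds of the form $m/k^{O(1)}$, where $m$ is the number of sets~\cite{MV,MTV,FNSZ}, say nothing when $k=\Theta(m)$.

Our tools have well-known sources. Lemma~\ref{lem:level} is a form of the level-$k$ inequality~\cite{KKL}, used for communication bounds in~\cite{GKKRW}. Lemma~\ref{lem:noise} is a special case of the analyticity of Markov semigroups~\cite{Stein}. Lemma~\ref{lem:ratio} uses Dobrushin's induction~\cite{Dob} and the locality of the logarithm of a partition function~\cite{BCKL,PR}. Controlling a function through its Taylor coefficients is the idea behind Barvinok's method~\cite{Bar}. We prove the versions that we need.

Our results concern constant $d$, $r$ and $p$, and adversarial order. We give no explicit bound on $\beta$ in Theorem~\ref{thm:main}.

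\section{Preliminaries}

\subsection{Notation and Parameters}

Space is the number of bits kept between consecutive sets. Computation is unrestricted and may depend on $n$. The lower bounds also allow a free random tape.

Let $f$ be a bounded function of independent variables $X_i$, which we call \emph{slots}. For a set $I$ of slots, the Efron--Stein component of $f$ is
\[
f^{=I}=\sum_{J\subseteq I}(-1)^{|I\setminus J|}\,\E[f\mid X_J].
\]
The map $f\mapsto f^{=I}$ is an orthogonal projection. The function $f^{=I}$ has mean zero in each slot of $I$, and
\[
|f^{=I}|\le2^{|I|}\|f\|_\infty,\qquad \E[f\mid X_I]=\sum_{J\subseteq I}f^{=J}.
\]
For $z\in\mathbb C$ let $\cN_zf=\sum_Iz^{|I|}f^{=I}$. For $z\in[0,1]$ this operator resamples each slot independently with probability $1-z$.

\subsection{Two Analytic Lemmas}

\begin{lemma}\label{lem:level}
Suppose the slots are divided into lists, each consisting of at least $h$ identically distributed slots. Let $g$ take values in $[0,1]$ and be invariant under permuting the slots of a list. If $|I|\le\sigma\le h/6$, then
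\[
\E|g^{=I}|\le(192\sigma/h)^{|I|/2}\,(\E g+2^{-\sigma}).
\]
\end{lemma}

\begin{proof}
Let $j=|I|$. The case $j=0$ is trivial. Put $\phi=(\operatorname{sign}g^{=I})^{=I}$, so that $\E|g^{=I}|=\E[g\phi]$ and $|\phi|\le2^j$. Choose disjoint blocks of $b=\lfloor h/j\rfloor\ge h/(2j)$ slots, one block for each slot of $I$ and from the same list as that slot. Let $U$ be the average of $\phi$ over the $b^j$ ways of taking one argument from each block. By symmetry, $\E[g\phi]=\E[gU]$.

Take an even integer $u$ with $\sigma/j\le u\le3\sigma/j\le b$, and expand $\E[U^u]$. A term vanishes if some slot occurs in it exactly once. In a surviving term, the $u$ choices from each block therefore take at most $u/2$ distinct values. This leaves at most $\binom b{u/2}(u/2)^u\le(2bu)^{u/2}$ possibilities per block. Hence
\[
\|U\|_u\le2^j(2u/b)^{j/2}\le2^j(12\sigma/h)^{j/2}.
\]
H\"older's inequality gives $\E[gU]\le(\E g)^{1-1/u}\|U\|_u$. Finally, $x^{1-1/u}\le2^{\sigma/u}(x+2^{-\sigma})$ for all $x\ge0$, and $2^{\sigma/u}\le2^j$.
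\end{proof}

\begin{lemma}\label{lem:noise}
For every $q\ge2$ there is a convex open subset $\Omega$ of the unit disc, containing $[0,1)$, such that $\|\cN_zf\|_q\le\|f\|_q$ for all $z\in\Omega$ and all complex-valued $f$ of any number of slots.
\end{lemma}

\begin{proof}
The operator acts on one slot at a time, so by Fubini's theorem it suffices to treat a single slot. There $\cN_zf=\E f+z(f-\E f)$.

Let $\phi(w)=|1+w|^q-1-q\operatorname{Re}w$. By strict convexity, $\phi(w)>0$ for $w\ne0$. It has order $|w|^2$ near $0$ and order $|w|^q$ near infinity. So $\phi(w)$ is within constant factors of $|w|^2+|w|^q$. Hence there is $z_0\in(0,1)$ with $\phi(zw)\le\phi(w)$ whenever $|z|\le z_0$.

Let $|z|\le z_0$. If $\E f=0$, the claim is trivial. Otherwise scale so that $f=1+g$ with $\E g=0$. Then
\[
\E|1+zg|^q=1+\E\phi(zg)\le1+\E\phi(g)=\E|f|^q.
\]
The claim also holds at $z=1$, and $\cN_z$ is affine in $z$. We may therefore take $\Omega$ to be the interior of the convex hull of this disc and the point $1$.
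\end{proof}

Map $\Omega$ conformally onto the unit disc, fixing $0$, and apply Schwarz's lemma. This shows that for each $z\in\Omega$ there is $\omega<1$ such that every polynomial $\Psi$ with a zero of order at least $D$ at $0$ satisfies
\begin{equation}\label{eq:schwarz}
|\Psi(z)|\le\omega^D\sup_\Omega|\Psi|.
\end{equation}

\section{Algorithms}\label{sec:alg}

The upper bounds in Theorem~\ref{thm:equiv} use standard sampling ideas~\cite{HP,SSSV}.

\paragraph{Algorithm.}
Given $\alpha>\alpha^*(P)$, choose $R$ and $\beta$ for which the maximum in the definition of $\alpha^*(P)$ is at most $\alpha$ for all large $n$.
\begin{enumerate}
\item Compute $\hat\nu$ with $\|\hat\nu-\nu_R(G)\|_1\le\beta/2$.
\item Return the midpoint of the range of $P$ over the instances $H$ with $\|\hat\nu-\nu_R(H)\|_1\le\beta/2$.
\end{enumerate}

\paragraph{Analysis.}
The range contains $P(G)$ and has length at most $2\alpha n$. It remains to implement the first step.

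\begin{lemma}\label{lem:alg}
In each of the four models, the first step can be carried out with probability at least $2/3$.
\end{lemma}

\begin{proof}
There are constantly many classes of balls, so a constant number of random balls suffices. They can be explored with $O(1)$ queries, or with $R$ passes and $O(\log n)$ bits.

For a single pass, let $a=O(1)$ bound the number of elements in a ball. Sample each element with probability $\pi=n^{-1/(2a)}$ and store every set that contains a sampled element. With high probability this takes $O(\pi n\log n)$ bits. If all elements at distance less than $R$ from $v$ are sampled, we can detect this and recover the ball of $v$. We then count that ball with the inverse of the probability of this event. The resulting counts are unbiased. Each term has variance at most $\pi^{-a}=\sqrt n$ and is independent of all but $O(1)$ others. Chebyshev's inequality completes the proof.
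\end{proof}

\section{A Communication Lower Bound}\label{sec:comm}

\subsection{The Problem}

Fix $T$ players and a finite set of \emph{kinds}. Each kind belongs to one player and has an arity between $1$ and $d$. A \emph{pattern} is a finite collection of tuples of points. Each tuple has a kind and consists of distinct points, as many as the arity of that kind. Tuples of the same player must be disjoint. Isomorphisms preserve kinds and positions within tuples. We write $|F|$ for the number of tuples of a pattern $F$, and $F_c$ for the tuples of player $c$.

Two tuples are adjacent if they share a point, and this defines connected patterns. A tuple meets at most $\Delta=dT$ tuples, itself included. By traversing a spanning tree, we see that it lies in at most $\Delta^{2j}$ connected subpatterns of size $j$. For a connected pattern $C$, let $x_C(G)$ be the number of subpatterns of $G$ isomorphic to $C$.

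Let $G$ and $H$ be patterns with the same number of tuples of each kind, and let $\eta\in(0,1)$. Each kind has a list of slots, with one slot for each tuple of that kind and $\lceil\eta n\rceil$ \emph{spare} slots. The input distribution for $G$ is as follows, and that for $H$ is analogous.
\begin{enumerate}
\item Each point receives an independent uniform ID from $[0,1)$.
\item Each tuple is kept independently with probability $1-\eta$. A kept tuple writes the IDs of its points in its slot.
\item Every other slot receives a \emph{filler}, an independent uniform vector of the right arity.
\end{enumerate}
A player sees the lists of its own kinds, each as a multiset. The players write $t\ge T$ messages of $s$ bits on a blackboard, in a fixed order of speakers. The transcript determines whether they accept.

\begin{theorem}\label{thm:comm}
Fix $d,T,t,\eta$ and the kinds, and let $\gamma=1/(6(d+2)^t)$. There is $\tau_0>0$ such that, for $1\le s\le\tau_0n$, the acceptance probabilities of any protocol on $G$ and $H$ differ by at most $2\Xi+2^{-s}$, where
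\[
\Xi=\sum_C|x_C(G)-x_C(H)|\,(s/n)^{\gamma|C|}
\]
and $C$ ranges over the isomorphism classes of connected patterns.
\end{theorem}

We may assume that the protocol is deterministic and that $\Xi\le1/2$. Take $\Omega$ from Lemma~\ref{lem:noise} with $q=T+1$, and take $\omega$ from \eqref{eq:schwarz} at $z=1-\eta$. Fix an integer $K$ with $\omega^K\le2^{-t-3}$, and put
\[
\tau=s/n,\quad D=Ks,\quad\sigma=\sqrt\tau\,n,\quad\theta=\tau^{1/5},\quad\lambda_j=\theta^{1/(d+2)^j},\quad\lambda=\lambda_t.
\]
When $\tau_0$ is small enough,
\begin{equation}\label{eq:par}
D\le\frac{\eta n}2,\qquad \sigma\ge ts+D\log_2\frac2\theta,\qquad\frac{192\sigma}{\eta n/2}\le\theta^2.
\end{equation}
Below we will also use that $\theta$ is smaller than any prescribed constant.

\subsection{The Generating Polynomial}

Consider formal series $\sum_Fa_F[F]$ over isomorphism classes of patterns, with the product $[F][F']=[F\sqcup F']$. The degree of $[F]$ is $|F|$, and each degree has finitely many classes. A series with constant term $1$ has a formal inverse and a formal logarithm. For $\mu>0$ the norm
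\[
\Big\|\sum_Fa_F[F]\Big\|_\mu=\sum_F|a_F|\,\mu^{|F|}
\]
is submultiplicative. Define $Z_G=\sum_{F\subseteq G}[F]$, and note that $Z_{G\sqcup G'}=Z_GZ_{G'}$.

\begin{lemma}\label{lem:ratio}
The series $W=Z_H/Z_G$ satisfies $\|W-1\|_\lambda\le2\Xi$.
\end{lemma}

\begin{proof}
Let $\mu=1/(3\Delta^22^\Delta)$. We first show by induction on $|F|$ that, for every pattern $F$ and every $e\in F$,
\begin{equation}\label{eq:dob}
\|Z_F/Z_{F-e}-1\|_\mu\le1/2.
\end{equation}
Group the subpatterns containing $e$ by the component $C$ of $e$. This gives
\[
Z_F-Z_{F-e}=\sum_{C\ni e}[C]\,Z_{F-N(C)},
\]
where $N(C)$ is the set of tuples meeting $C$. The ratio $Z_{F-N(C)}/Z_{F-e}$ is a product of at most $\Delta|C|$ ratios $Z_{F'-e'}/Z_{F'}$ with $F'\subseteq F-e$. By induction each of these has norm at most $2$. So the left side of \eqref{eq:dob} is at most $\sum_{j\ge1}(\Delta^22^\Delta\mu)^j=1/2$. Telescoping \eqref{eq:dob} gives $\|\log Z_F\|_\mu\le|F|$.

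Now define $\psi(C)=\sum_{F\subseteq C}(-1)^{|C\setminus F|}\log Z_F$. This depends only on the class of $C$, and $\log Z_G=\sum_{C\subseteq G}\psi(C)$. If $C$ is disconnected, then $\psi(C)=0$, because $\log Z$ is additive over disjoint unions.

Expand $\log Z_F$ as a sum over sequences of nonempty subpatterns of $F$. The alternating sum defining $\psi(C)$ retains only the sequences whose union is $C$. Hence every term of $\psi(C)$ has degree at least $|C|$. For small $\tau_0$ we have $\lambda\le\mu$ and $4\lambda/\mu\le\tau^\gamma$, so
\[
\|\psi(C)\|_\lambda\le(\lambda/\mu)^{|C|}\,2^{|C|}|C|\le\tau^{\gamma|C|}.
\]
Therefore $\|\log Z_H-\log Z_G\|_\lambda\le\Xi$, and $\|W-1\|_\lambda\le e^\Xi-1\le2\Xi$.
\end{proof}

\subsection{The Acceptance Functional}

For a partial or complete transcript $\Pi$, let $f_{c,\Pi}$ be the indicator that the input of player $c$ is consistent with its messages in $\Pi$. This function is invariant under permuting the slots of a list. Its Efron--Stein components are taken with respect to independent uniform slots.

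Let $F$ be a pattern that fits in the lists. Place its tuples in distinct slots, and let $\xi$ assign independent uniform IDs to its points. Define
\[
\Lambda(F)=\sum_{\Pi\text{ accepting}}\E_\xi\prod_cf_{c,\Pi}^{=F_c}\big(\xi(F_c)\big),
\qquad
\cL_z([F])=z^{|F|}\Lambda(F),
\]
and extend $\cL_z$ linearly. By symmetry, $\Lambda(F)$ depends only on the class of $F$.

If exactly the tuples of $G'\subseteq G$ are kept, the protocol accepts with probability $\sum_{F\subseteq G'}\Lambda(F)$. Averaging over $G'$ shows that the two acceptance probabilities are $\cL_{1-\eta}(Z_G)$ and $\cL_{1-\eta}(Z_H)$.

Now let $F$ be any pattern with $|F|\le D$. Place $G\sqcup F$ so that $F$ occupies spare slots. Let $h_{c,\Pi}=\sum_{J\subseteq G_c}f_{c,\Pi}^{=J\cup F_c}$. Equivalently, fix the slots of $G_c$, regard $f_{c,\Pi}$ as a function of the spare slots, and take its component at $F_c$. From the definitions,
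\begin{equation}\label{eq:shift}
\cL_z(Z_G[F])=z^{|F|}\sum_{\Pi\text{ accepting}}\E_\xi\prod_c(\cN_zh_{c,\Pi})\big(\xi(G_c),\xi(F_c)\big),
\end{equation}
where $\cN_z$ acts on the slots of $G_c$ only.

We bound this quantity in two ways. The first bound allows complex $z$ but pays for the number of transcripts.

\begin{lemma}\label{lem:crude}
If $|F|\le D$ and $z\in\Omega$, then $|\cL_z(Z_G[F])|\le2^{ts}\lambda^{|F|}$. The same holds for $H$.
\end{lemma}

\begin{proof}
The tuples of one player are disjoint, so the arguments of each factor in \eqref{eq:shift} are independent and uniform. By H\"older's inequality and Lemma~\ref{lem:noise}, each transcript contributes at most $\prod_c\|h_{c,\Pi}\|_q$.

Let $j=|F_c|$. If $j=0$, then $\|h_{c,\Pi}\|_q\le1$. Otherwise $\|h_{c,\Pi}\|_\infty\le2^j$, while Lemma~\ref{lem:level} and \eqref{eq:par} give $\|h_{c,\Pi}\|_1\le2\theta^j$. Hence $\|h_{c,\Pi}\|_q\le(4\theta^{1/q})^j$. This is at most $\lambda^j$ for small $\tau_0$, because $q<(d+2)^t$. There are at most $2^{ts}$ transcripts.
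\end{proof}

The second bound is for real $z$ and loses nothing.

\begin{lemma}\label{lem:fine}
If $|F|\le D$ and $z\in[0,1]$, then $|\cL_z(Z_G[F])|\le\lambda^{|F|}$.
\end{lemma}

\begin{proof}
For such $z$, formula \eqref{eq:shift} is an average over the contents of the slots of $G$, which are independent of the IDs of $F$. Fix these contents, and regard each $f_{c,\Pi}$ as a function of the spare slots alone. Define
\[
a_j(F)=\sum_{\Pi\text{ of }j\text{ messages}}\E_\xi\prod_c\big|f_{c,\Pi}^{=F_c}(\xi(F_c))\big|.
\]
It suffices to prove $a_j(F)\le\lambda_j^{|F|}$ for all $j\le t$ and all $F$ with $|F|\le D$. We have $a_j(\emptyset)=1$ for all $j$, and $a_0(F)=0$ for $F\ne\emptyset$. We proceed by induction on $j$.

Let $F\ne\emptyset$, and suppose that player $c$ sends message $j$. Put $F^-=F\setminus F_c$. Split $F_c$ into the tuples $A$ that meet $F^-$ and the tuples $I$ that do not. Since the tuples of $F_c$ are disjoint, $|A|\le d|F^-|$. Hence
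\begin{equation}\label{eq:third}
|I|+|F^-|\ge|F|/(d+1).
\end{equation}

Fix a transcript $\Pi$ of $j-1$ messages, and fix the IDs of all points outside $I$. For a next message $M$ and a subset $A'\subseteq A$, let $g_{M,A'}$ be $f_{c,\Pi M}$ with the slots of $A'$ fixed to $\xi(A')$. Then
\[
f_{c,\Pi M}^{=F_c}\big(\xi(F_c)\big)=\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}\,g_{M,A'}^{=I}\big(\xi(I)\big).
\]
The function $g_{M,A'}$ is symmetric in at least $\eta n/2$ free slots of each of its kinds. The IDs of $I$ occur in no other player's factor, so we may average over them. Lemma~\ref{lem:level} and \eqref{eq:par} give
\[
\E\big|g_{M,A'}^{=I}\big|\le\theta^{|I|}\big(\E g_{M,A'}+2^{-\sigma}\big).
\]
Summing over the message returns us to the previous step:
\[
\sum_M\E g_{M,A'}=\E\big[f_{c,\Pi}\mid X_{A'}=\xi(A')\big]\le\sum_{A''\subseteq A}\big|f_{c,\Pi}^{=A''}(\xi(A''))\big|.
\]
The other players' factors do not depend on $M$, and their product is at most $2^{|F^-|}$ in absolute value. Multiply by these factors, average over the IDs, and sum over $\Pi$. We obtain
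\[
a_j(F)\le\theta^{|I|}\,2^{|A|}\Big(\sum_{A''\subseteq A}a_{j-1}(F^-\cup A'')+2^{ts-\sigma}\,2^{|F^-|}\Big).
\]
By induction, each term of the inner sum is at most $\lambda_{j-1}^{|F^-|}$. By \eqref{eq:par}, the last term is at most $\theta^{|F^-|}$. Using $\theta\le\lambda_{j-1}$ and \eqref{eq:third},
\[
a_j(F)\le2\cdot4^{|A|}\,\lambda_{j-1}^{|I|+|F^-|}\le\big(8\lambda_{j-1}^{1/(d+1)}\big)^{|F|}\le\lambda_j^{|F|},
\]
where the last step holds for small $\tau_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Let $W_D$ consist of the terms of $W$ of degree at most $D$. Since $Z_H=Z_GW$, the difference $Z_H-Z_GW_D$ has no terms of degree at most $D$. It is a finite combination of patterns that fit in the lists. So
\[
\Psi(z)=\cL_z(Z_H)-\cL_z(Z_GW_D)
\]
is a polynomial with a zero of order at least $D$ at $0$. By Lemmas~\ref{lem:ratio} and~\ref{lem:crude},
\[
\sup_\Omega|\Psi|\le2^{ts}(1+\|W\|_\lambda)\le3\cdot2^{ts}.
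\]
Now \eqref{eq:schwarz} gives $|\Psi(1-\eta)|\le3\cdot2^{ts}\omega^{Ks}\le2^{-s}$. By Lemmas~\ref{lem:ratio} and~\ref{lem:fine},
\[
|\cL_{1-\eta}(Z_GW_D)-\cL_{1-\eta}(Z_G)|\le\|W-1\|_\lambda\le2\Xi.
\]
Adding the two bounds proves the theorem.
\end{proof}

\section{Lower Bounds for Streams}

\subsection{From Patterns to Streams}

A coloring of the elements of an instance with $Q$ colors is \emph{valid} if no set repeats a color and distinct sets with the same set of colors are disjoint. We use one player for each nonempty $c\subseteq[Q]$ with $|c|\le d$. This player owns the sets whose set of colors is $c$.

The \emph{type} of a non-isolated element is its color together with the at most $r$ players whose sets contain it. The kind of a set is the list of the types of its elements, in increasing order of color. We allow every kind that occurs in some validly $Q$-colored $(d,r)$-instance. A validly colored instance is then a pattern. Its subpatterns inherit their kinds from it.

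The players must turn real-valued IDs into consistent names in $[n]$ without communicating. The next lemma does this.

\begin{lemma}\label{lem:stream}
For all $d,r,Q,p$ and $\delta\in(0,1/2)$ there are $\gamma,\tau_0>0$ such that the following holds for large $n$. Let $G,H$ be validly $Q$-colored $(d,r)$-instances on $[n]$. Suppose they have the same number of sets of each kind and at most $(1-\delta)n$ non-isolated elements.

Then there are random streams satisfying items 1 and 2 of Theorem~\ref{thm:main}, on which the acceptance probabilities of any $p$-pass algorithm with $1\le s\le\tau_0n$ bits differ by at most $2\Xi+2^{-s}$.
\end{lemma}

\begin{proof}
Let $n_y$ be the number of elements of type $y$. This is determined by the numbers of sets of each kind, so it is the same for $G$ and $H$. Let $b$ be a large constant and $b'=\lfloor(1+\delta)b\rfloor$. For each type $y$, divide $[0,1)$ into $\lfloor n_y/b\rfloor+1$ equal intervals, called \emph{bins}. Reserve $b'$ names for each bin of each type. This uses at most $(1+\delta)(1-\delta)n+O(1)\le n$ names.

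Each player proceeds as follows. For each type and each of its bins, the player sorts the IDs that occur in its lists at positions of that type and fall in that bin. It gives the $i$th smallest ID the $i$th name of the bin, provided $i\le b'$. It then outputs, in lexicographic order, the sets all of whose entries received names. The stream is the concatenation of the players' outputs.

\emph{Validity.} A name is used at most once by each player, and only by the at most $r$ players of its type. Sets of different players have different sets of colors. So the stream is always a $(d,r)$-instance on $[n]$.

\emph{Closeness.} Call a bin \emph{clean} if it holds at most $b'$ elements of $G$, none of them lies in a set that was not kept, and no filler ID of that type falls in it. In a clean bin, all players of the type see the same IDs and assign the same names.

Let $X$ be the number of fillers and $Y$ the number of elements in bins that are not clean. All but $rY$ sets of $G$ appear in the stream under one injective renaming. The stream has at most $X+rY$ other sets. So its distance from $G$ is at most $X+2rY$.

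The number of other elements in the bin of a given element is binomial with mean at most $b$. By Chebyshev's inequality, for large $b$ that bin is overfull with probability at most $\delta^2/(8r)$. At most $2dX$ further bins fail to be clean, and each holds at most $b'$ elements. Hence
\[
\E[X+2rY]\le\delta^2n/4+(4drb'+1)\,\E X.
\]
We have $\E X=O(\eta n)$, with a constant that depends only on $d,r,Q$. For small $\eta$ the right side is at most $\delta^2n$, and Markov's inequality gives item 2.

\emph{Indistinguishability.} The players simulate $p$ passes with $t=pT$ messages by writing the memory state on the blackboard. Theorem~\ref{thm:comm} now applies.
\end{proof}

\subsection{Equalizing the Statistics}

Theorem~\ref{thm:comm} needs the small counts to agree exactly or nearly exactly. We obtain this from approximate agreement by a small edit.

\begin{lemma}\label{lem:equal}
For all $d,r$ and $\delta\in(0,1/2)$ there are $Q$ and $\delta'\in(0,\delta/2]$ with the following property. For every $R$ there is $\beta>0$ such that, for large $n$, any $G,H$ with $\|\nu_{R+3}(G)-\nu_{R+3}(H)\|_1\le\beta$ can be replaced by validly $Q$-colored $(d,r)$-instances $G^*,H^*$ on $[n]$ satisfying:
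\begin{enumerate}
\item $\dist(G,G^*)\le\delta n/2$ and $\dist(H,H^*)\le\delta n/2$;
\item each has at most $(1-\delta')n$ non-isolated elements;
\item $x_C(G^*)=x_C(H^*)$ for every connected $C$ with $|C|\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta'=\delta/(64r)$ and $Q=\lceil(dr)^2/\delta'\rceil$. Color the elements of $G$ independently and uniformly, and independently \emph{discard} each element with probability $4\delta'$. Remove every set that contains a discarded element, or an element sharing its color with another element within distance two. The result $G'$ is validly colored. The expected number of removed sets is at most $5\delta'rn\le\delta n/8$. Define $H'$ in the same way.

Let $x(G')$ be the vector of counts $x_C(G')$ with $|C|\le R$. Share each subpattern equally among its elements. The share of an element is a bounded function of its $(R+3)$-ball in $G$ and the random choices in that ball. Hence $\|\E x(G')-\E x(H')\|_1=O(\beta n)$. Here and below, constants may depend on $d,r,Q,R$ but not on $\beta$.

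Each random choice affects $O(1)$ sets and counts. By the bounded differences inequality, for large $n$ there are outcomes in which each instance loses at most $\delta n/4$ sets, each has at least $2\delta'n$ isolated elements, and
\[
\|x(G')-x(H')\|_1=O(\beta n).
\]

Let $\Gamma$ be the lattice generated by the vectors $x(B)$, over all validly $Q$-colored $(d,r)$-instances $B$ of any size. Fix a basis of $\Gamma$. Since $x$ is additive over disjoint unions, each basis vector has the form $x(B_i^+)-x(B_i^-)$ for fixed instances $B_i^\pm$. We can therefore write
\[
x(G')-x(H')=\sum_ia_i\big(x(B_i^+)-x(B_i^-)\big)
\]
with integers $a_i$ satisfying $\sum_i|a_i|=O(\beta n)$.

If $a_i>0$, add $a_i$ disjoint copies of $B_i^-$ to $G'$ and $a_i$ disjoint copies of $B_i^+$ to $H'$. If $a_i<0$, add $|a_i|$ copies with the roles reversed. The count vectors are now equal. For small $\beta$ the additions fit on $\delta'n$ of the isolated elements, and they add at most $r\delta'n\le\delta n/4$ sets.
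\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Q$ and $\delta'$ from Lemma~\ref{lem:equal}. Take $\gamma$ from Lemma~\ref{lem:stream}, applied with $\delta'$. Let $R'=\lceil3/(\gamma\epsilon)\rceil$ and $R=R'+3$, and take $\beta$ from Lemma~\ref{lem:equal} for $R'$.

Apply Lemma~\ref{lem:stream} to $G^*,H^*$ with $s=\lceil n^{1-\epsilon}\rceil$. Items 1 and 2 follow. Each instance has at most $rn$ sets, so
\[
\Xi\le2rn\sum_{j>R'}\big(\Delta^2(s/n)^\gamma\big)^j=O(n^{-2}).
\]
Thus $2\Xi+2^{-s}\le1/n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Section~\ref{sec:alg} gives the upper bounds. A query can be answered with one pass, so it suffices to prove the lower bound in model (iv).

Suppose that a $p$-pass algorithm with $n^{1-\epsilon}$ bits has error $\alpha<\alpha^*(P)$. Choose $\delta<1/10$ with $\alpha+L\delta<\alpha^*(P)$, and take $R,\beta$ from Theorem~\ref{thm:main}. For infinitely many $n$ there are $G,H$ with
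\[
\|\nu_R(G)-\nu_R(H)\|_1\le\beta\quad\text{and}\quad P(G)-P(H)>2(\alpha+L\delta)n.
\]
Accept when the estimate exceeds $(P(G)+P(H))/2$. This accepts $\tilde G$ with probability at least $2/3-\delta$ and $\tilde H$ with probability at most $1/3+\delta$, contradicting Theorem~\ref{thm:main}.
\end{proof}

\section{Application to Maximum Coverage and Unique Coverage}

\subsection{The Upper Bound}

\begin{proof}[Proof of Theorem~\ref{thm:cov}, part 1]
Suppose there are $m$ sets. For $x\in[0,1]^m$ let $x(v)=\sum_{S\ni v}x_S$, and define
\[
\LP=\max\Big\{\sum_v\min(1,x(v)):\ \sum_Sx_S\le k\Big\}.
\]
Ageev and Sviridenko~\cite{AS} proved that $\rho_r\LP\le\opt\le\LP$ when every element lies in at most $r$ sets. So it suffices to estimate $\LP$ within $\pm\zeta n$. Such programs are known to be locally approximable~\cite{KMW}, and we include a short argument.

By duality, $\LP=\min_{0\le y\le d}(yk+V(y))$, where
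\[
V(y)=\max_{x\in[0,1]^m}\ \sum_v\min(1,x(v))-y\sum_Sx_S.
\]
This objective is concave. It has a supergradient with coordinates $|\{v\in S:x(v)<1\}|-y\in[-d,d]$. Run $J$ steps of projected supergradient ascent from $0$ with step size $1/(d\sqrt J)$. By the standard guarantee, the average iterate is within $dm/\sqrt J\le drn/\sqrt J$ of $V(y)$.

Each step is local and respects isomorphisms. Hence the value of the average iterate, divided by $n$, is a linear function of $\nu_R$ for some $R=O(J)$, with coefficients bounded uniformly in $y$. Taking $J$ large and applying Lemma~\ref{lem:alg} gives the required estimate.
\end{proof}

\subsection{A Linear Lower Bound}

An \emph{$N$-lift} of an instance $B$ has $N$ copies of each set and each element. For each incidence $v\in S$ of $B$, a perfect matching determines which copy of $v$ lies in which copy of $S$. In a \emph{random} lift these matchings are independent and uniform. Coloring each element by its image in $B$ gives a valid coloring, with $N$ sets of each kind that occurs.

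\begin{lemma}\label{lem:lift}
Let $B_1,B_2$ be fixed lifts of $B$. Let $G,H$ be random lifts of $B_1,B_2$, respectively, such that both are $N$-lifts of $B$. There is a constant $K$, independent of $N$, such that for every $j\ge1$,
\[
\E\sum_{|C|=j}|x_C(G)-x_C(H)|\le K^j.
\]
\end{lemma}

\begin{proof}
Call a set \emph{bad} if its radius-$2j$ neighborhood in the incidence graph contains a cycle. Expose this neighborhood in breadth-first order. It has at most $K_0^j$ edges for a constant $K_0$. As long as $K_0^j$ is small compared with $N$, each exposed edge returns to a known node with probability $O(K_0^j/N)$. So a set is bad with probability $O(K_0^{2j}/N)$, and this bound is trivial for larger $j$. The expected number of bad sets is thus $O(K_0^{2j})$.

Pair the sets of $G$ with the sets of $H$ that lie over the same set of $B$. If neither member of a pair is bad, both neighborhoods are the same part of the universal cover of $B$. The two sets then lie in equally many copies of each $C$ with $|C|=j$. Any other pair contributes at most $2\Delta^{2j}$ to the difference.
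\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cov}, part 2]
Let $\zeta'$ be small compared with $\zeta$, and let $w$ be a large constant. The elements of $B$ are the $r$-subsets of $[w]$. For each $c\in[w]$, $B$ has the set $S_c=\{A:c\in A\}$. Thus $d=\binom{w-1}{r-1}$. For a multiple $N$ of $r$, put $n'=N\binom wr$ and $k=wN/r$.

\emph{The instance with a perfect solution.} Let $B_1$ be the following $r$-lift of $B$. For $i\in\mathbb Z_r$, the element $(A,i)$ lies in the set $(S_c,i+a)$ when $c$ is the $a$th smallest member of $A$. The sets $(S_c,0)$ partition the elements of $B_1$. Let $G$ be a random $(N/r)$-lift of $B_1$. It has $k$ sets that partition its $n'$ elements, so both of its optima equal $n'$.

\emph{The instance without one.} Let $H$ be a random $N$-lift of $B$. Fix a choice of at most $k$ sets. Suppose it takes a fraction $x_c$ of the copies of $S_c$, and let $\bar x\le1/r$ be the average of the $x_c$. A copy of $A$ lies in a chosen copy of $S_c$ with probability $x_c$, independently over $c\in A$.

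A random $r$-subset of $[w]$ is within total variation distance $r^2/w$ of $r$ independent samples. So, up to an error of $r^2/w\le\zeta'$, the expected fractions of covered and uniquely covered elements are
\[
1-(1-\bar x)^r\le\rho_r
\qquad\text{and}\qquad
r\bar x(1-\bar x)^{r-1}\le(1-1/r)^{r-1}.
\]
A transposition in one of the matchings changes either count by at most $2$. By Azuma's inequality over the $rn'$ matching edges, an excess of $\zeta'n'$ has probability at most $\exp(-\zeta'^2n'/(8r))$. For large $w$ this permits a union bound over all $2^{wN}$ choices. With probability $1-o(1)$, the two optima of $H$ are therefore at most $(\rho_r+2\zeta')n'$ and $((1-1/r)^{r-1}+2\zeta')n'$.

\emph{Indistinguishability.} Let $\delta=\min\{1/20,\zeta'/(2d)\}$. Given a large $n$, choose $N$ with $n/2\le n'\le(1-\delta)n$, and pad both instances with isolated elements. Apply Lemma~\ref{lem:stream} with $s=\lfloor\tau n\rfloor$ for a small constant $\tau\le\tau_0$. By Lemma~\ref{lem:lift},
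\[
\E\,\Xi\le\sum_{j\ge1}(K\tau^\gamma)^j\le1/100.
\]
We can thus fix $G$ and $H$ with $\Xi\le1/20$ for which the bounds on the optima hold.

Changing $\delta n$ sets changes either optimum by at most $d\delta n\le\zeta'n'$. For small $\zeta'$, an estimate within the stated factor would distinguish $\tilde G$ from $\tilde H$ with advantage at least $1/3-2\delta$. This exceeds $2\Xi+2^{-s}$ for large $n$, a contradiction.
\end{proof}

In these instances a random choice of $k$ sets covers $\Omega(n)$ elements in expectation. The additive error in part 1 is then negligible, so the two parts match for \mc.

The same argument applies to parameters that are not additive over components. Let $B=B_1=K_4$, and let $B_2$ be two disjoint copies of $K_4$. With probability $1-o(1)$, a random lift of $K_4$ has edge expansion bounded below by a positive constant~\cite{AL}. Every lift of $B_2$ has a bisection with no crossing edges. Lemmas~\ref{lem:stream} and~\ref{lem:lift} therefore show that estimating the minimum bisection of a graph of maximum degree $3$ within any constant factor takes $\Omega(n)$ bits in any constant number of passes.

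\end{document}
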